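\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Uniqueness of ergodic Gibbs measures for the six-vertex model with acute weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The six-vertex model is in its disordered regime when the weights $a,b,c$ are the side lengths of a triangle. It is then predicted to have exactly one ergodic Gibbs measure for each non-frozen slope, and a strictly convex surface tension. We prove both predictions whenever the triangle is acute. This includes the isotropic model $a=b=1$ for all $0<c<\sqrt2$. The proof swaps two independent samples along infinite paths of disagreement, and uses neither integrability nor positive association.
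\end{abstract}

\maketitle

\section{Introduction}

A \emph{six-vertex configuration} is an orientation of the edges of $\Z^2$ with two incoming and two outgoing edges at each vertex. The six local arrangements receive weights $a,a,b,b,c,c$. Configurations are the gradients of graph homomorphisms from the faces of $\Z^2$ to $\Z$, and the case $a=b=c$ is square ice.

We are interested in listing the ergodic Gibbs measures of the model. Each has a \emph{slope} in $[-1,1]^2$, which records the average directions of the horizontal and vertical arrows. The answer is expected to depend on
\[
\Delta=\frac{a^2+b^2-c^2}{2ab}.
\]
In the disordered regime $|\Delta|<1$, Bethe ansatz computations predict that every slope in $(-1,1)^2$ belongs to exactly one ergodic Gibbs measure, and that the surface tension is a strictly convex function of the slope \cite{SYY,Nolden,BS,Resh}. The regime $|\Delta|<1$ consists of the triples $(a,b,c)$ which form a triangle. To our knowledge, the rigorous results for general slopes are the following.
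\begin{itemize}
\item On the free-fermion surface $a^2+b^2=c^2$ the model is a dimer model, and both predictions follow from Kenyon--Okounkov--Sheffield \cite{KOS}. Near this surface, states with Gaussian fluctuations are constructed in \cite{GMT}.
\item When $a=c\ge b$ or $b=c\ge a$ the height function has convex interactions on a planar graph, and Sheffield's theory \cite{Sheffield} applies; see the discussion in \cite[Section 8]{CPST}.
\item When $c\ge\max(a,b)$ the model is stochastically monotone, and Lammers--Tassy \cite{LT} proved strict convexity. Uniqueness does not follow, as the interactions are not planar.
\item When $\Delta>1$ the picture is different. Aggarwal \cite{Aggarwal} showed that an open set of slopes carries no ergodic Gibbs measure, and proved uniqueness on the boundary of this set.
\end{itemize}
Much more is known at slope zero, including delocalization and scaling limits \cite{CPST,DKMO,DKLM,ADHLM}. Uniqueness for all slopes does not seem to have been established on any open set of weights, nor strict convexity for the isotropic model with $c<a=b$.

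We prove both predictions under the assumption, in force from now on, that the triangle is acute:
\begin{equation}\label{eq:acute}
a^2<b^2+c^2,\qquad b^2<a^2+c^2,\qquad c^2<a^2+b^2 .
\end{equation}
Every value of $\Delta$ in $(0,1)$ is attained by such weights. Obtuse triangles are not covered.

\subsection{Notation}

\subsubsection{Configurations}
We write $\sigma(e)=1$ if the edge $e$ points right or up, and $\sigma(e)=-1$ otherwise. The weight $w_v(\sigma)$ of a vertex $v$ is $a$ if $\sigma$ is constant on its four edges, and $b$ if $\sigma$ takes one value on the two horizontal edges and the other value on the two vertical edges. In the remaining case $w_v(\sigma)=c$, and $v$ is called a \emph{saddle}.

Let $\Lambda\subset\Z^2$ be finite. Its \emph{inner} edges have two endpoints in $\Lambda$ and its \emph{boundary} edges have one. A \emph{pattern} on $\Lambda$ is an orientation of these edges with two incoming edges at each vertex of $\Lambda$. Its weight is $w_\Lambda=\prod_{v\in\Lambda}w_v$, and its restriction to the boundary edges is its \emph{boundary condition}. Put $\Lambda_n=[-n,n]^2\cap\Z^2$.

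\subsubsection{Gibbs measures}
A probability measure $\mu$ on configurations is a \emph{Gibbs measure} if for every finite $\Lambda$, given all edges other than the inner ones, the pattern on $\Lambda$ has law proportional to $w_\Lambda$ among the patterns with the given boundary condition.

Throughout, $\cL=N\Z^2$ for a fixed integer $N\ge1$. A measure is \emph{$\cL$-ergodic} if it is invariant and ergodic under the translations in $\cL$. The \emph{slope} $u(\mu)=(u_1,u_2)$ of an $\cL$-invariant measure consists of the means of $\sigma$ on horizontal and on vertical edges, averaged over a period. A slope is \emph{non-frozen} if it lies in $(-1,1)^2$.

\subsubsection{Height functions}
The height function $h$ of $\sigma$ is defined on faces, and is larger by one on the left of each arrow than on its right. We give it the parity of a fixed checkerboard coloring, which determines it up to an even constant. Diagonally opposite faces at a saddle have equal heights. We use the usual extension property:
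\begin{equation}\tag{E}\label{eq:E}
\begin{gathered}
\text{a function on a set of faces which has the correct parity and is}\\
\text{$1$-Lipschitz for the $\ell^1$ distance extends to a height function.}
\end{gathered}
\end{equation}
Call $\sigma$ \emph{$u$-flat} if $h(x)=u_1x_2-u_2x_1+o(|x|)$. A sample from an $\cL$-ergodic measure of slope $u$ is almost surely $u$-flat, by the ergodic theorem and the Lipschitz property (see \cite[Section 4.3]{CPST}). A sequence $\xi_n$ of boundary conditions of patterns on $\Lambda_n$ has \emph{asymptotic slope} $u$ if the heights which it prescribes around $\Lambda_n$ are uniformly within $o(n)$ of $u_1x_2-u_2x_1$ plus a constant.

\subsubsection{Surface tension}
Let $\mu_n$ be the law of the pattern on $\Lambda_n$ under an $\cL$-invariant measure $\mu$. With $H$ denoting Shannon entropy, set
\[
s(\mu)=\lim_{n\to\infty}\frac{H(\mu_n)+\mu(\log w_{\Lambda_n})}{|\Lambda_n|},
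\qquad
\tau(u)=-\max\{s(\mu)\colon u(\mu)=u\}.
\]
The convex function $\tau\colon[-1,1]^2\to\R$ is the \emph{surface tension}. It does not depend on $N$, since averaging $\mu$ over a period changes neither $s(\mu)$ nor $u(\mu)$.

\subsection{Results}

Our main result is the classification of the ergodic Gibbs measures of non-frozen slope.

\begin{thm}\label{thm:main}
Assume \eqref{eq:acute}. For each $u\in(-1,1)^2$ there is exactly one $\Z^2$-ergodic Gibbs measure $\mu_u$ of slope $u$. Moreover, for every $N$, it is the only $N\Z^2$-ergodic Gibbs measure of slope $u$.
\end{thm}

The second assertion says that translation symmetry is never broken to a periodic one. The same argument applies to the surface tension.

\begin{thm}\label{thm:convex}
Assume \eqref{eq:acute}. Then $\tau$ is strictly convex on $(-1,1)^2$.
\end{thm}

Together with \cite{LT}, this gives strict convexity whenever $|a^2-b^2|<c^2$, and so for the isotropic model at every $c>0$. The two theorems also identify finite-volume limits.

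\begin{cor}\label{cor:local}
Assume \eqref{eq:acute}, and let $\xi_n$ have non-frozen asymptotic slope $u$. Sample a pattern on $\Lambda_n$ with boundary condition $\xi_n$ and probability proportional to its weight. Its law, seen from a uniformly chosen vertex of $\Lambda_n$, converges to $\mu_u$.
\end{cor}

The starting point of the proof is an idea of Sheffield \cite{Sheffield}, in the form given to it by Chandgotia, Peled, Sheffield and Tassy \cite{CPST}. One exchanges two independent samples on an infinite set of disagreement. This costs no entropy, so the result is again a Gibbs measure, and a local modification in the style of Burton and Keane \cite{BK} then shows that the infinite set could not have been there. In those works the exchanged sets are level sets of the difference of heights, and the argument is completed by a planar non-coexistence theorem which requires positive association. We depart from this scheme in three ways.
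\begin{enumerate}
\item We exchange the samples along paths, called trails, which may cross each other. Condition \eqref{eq:acute} is what allows the weights to be split accordingly. This splitting is due to Cai, Liu and Lu \cite{CLL}, following McQuillan \cite{McQ}, who used it for approximate counting. Random swaps of infinite paths were used by Chandgotia, Sheffield and Wolfram \cite{CSW} to prove strict concavity of the entropy of three-dimensional dimers.
\item If there are at least two infinite trails, we show that they all have the same local statistics, in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}. It follows that their orientations carry no information (Section~\ref{sec:several}).
\item The case of exactly one infinite trail is where non-coexistence would be needed. We treat it by reversing segments of trails in four samples (Section~\ref{sec:single}). Reversing a path to move a pair of defects is a classical device \cite{HL,EL}. The way it is combined here with the order of points along the trail appears to be new.
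\end{enumerate}

\section{Optimal measures}\label{sec:optimal}

For a pattern $\eta$, let $m(\eta)\in\Z^2$ consist of the sums of $\eta$ over its horizontal and over its vertical edges. This vector is determined by the boundary condition. For $p\in\R^2$ define a probability measure on all patterns on $\Lambda_n$, and a pressure, by
\[
Q_n(\eta)=\frac{w_{\Lambda_n}(\eta)e^{p\cdot m(\eta)}}{Z_n(p)},
\qquad P(p)=\lim_{n\to\infty}\frac{\log Z_n(p)}{|\Lambda_n|}.
\]
The variational principle for shifts of finite type \cite{Ruelle,Keller} states that $P(p)$ is the maximum of $s(\mu)+p\cdot u(\mu)$ over $\cL$-invariant $\mu$. We call the maximizers \emph{$p$-optimal}. We use the following standard facts.

The $p$-optimal measures form a non-empty compact convex set, and almost all $\cL$-ergodic components of a $p$-optimal measure are $p$-optimal. The slopes of the $p$-optimal measures form the set
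\[
\Phi(p)=\{u\colon \tau(u)=p\cdot u-P(p)\}.
\]
As $\tau$ is convex, each non-frozen slope lies in some $\Phi(p)$. Finally, writing $D$ for relative entropy, the definitions show that an $\cL$-invariant $\mu$ is $p$-optimal if and only if
\begin{equation}\label{eq:opt}
D(\mu_n\|Q_n)=o(n^2).
\end{equation}

The next lemma is the Lanford--Ruelle theorem \cite{LR}. We recall the proof since we shall also apply it to pairs.

\begin{lemma}\label{lem:LR}
An $\cL$-invariant measure satisfying \eqref{eq:opt} is a Gibbs measure.
\end{lemma}

\begin{proof}
Fix a finite $\Lambda$ and a box $\Lambda'\supset\Lambda$. Let $\delta$ be the expected relative entropy, with respect to the Gibbs kernel, of the law of the inner edges of $\Lambda$ given the rest of the pattern on $\Lambda'$. Place $c'n^2$ disjoint $\cL$-translates of $\Lambda'$ in $\Lambda_n$. Under $Q_n$, the inner edges of the corresponding translates of $\Lambda$ are independent given all other edges, and are distributed according to the Gibbs kernels. The chain rule, superadditivity with respect to a product measure, and convexity give $D(\mu_n\|Q_n)\ge c'n^2\delta$. Hence $\delta=0$. Now let $\Lambda'$ increase to $\Z^2$.
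\end{proof}

\begin{lemma}\label{lem:flat}
Let $u$ be non-frozen, and suppose that some $\cL$-ergodic $p$-optimal measure has slope $u$.
\begin{enumerate}
\item If $\xi_n$ has asymptotic slope $u$, then the $Q_n$-probability $Q_n(\xi_n)$ of this boundary condition is $e^{-o(n^2)}$.
\item Every $\cL$-ergodic Gibbs measure of slope $u$ is $p$-optimal.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\delta>0$ and let $n'=\lfloor(1-\delta)n\rfloor$. Let $G$ be the set of patterns on $\Lambda_{n'}$ whose heights are within $\eps n$ of $u_1x_2-u_2x_1$ plus a constant. The given optimal measure assigns to $G$ a probability tending to one, so $Q_{n'}(G)=e^{-o(n^2)}$ by \eqref{eq:opt}. Since $|u_1|,|u_2|<1$, property \eqref{eq:E} shows that, for $\eps$ small in terms of $\delta$ and $u$ and for $n$ large, each pattern in $G$ extends to a pattern on $\Lambda_n$ with boundary condition $\xi_n$. The extension adds $O(\delta n^2)$ vertices. Thus $Q_n(\xi_n)\ge e^{-C\delta n^2}$ for large $n$, with $C$ independent of $\delta$. This proves (1).

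If $\mu$ is Gibbs, then $\mu_n$ and $Q_n$ have the same conditional laws given the boundary condition $\xi_n$. Therefore $D(\mu_n\|Q_n)\le\mu(-\log Q_n(\xi_n))$. The integrand is always $O(n^2)$, and under the hypothesis of (2) it is almost surely $o(n^2)$ by (1). This gives \eqref{eq:opt}.
\end{proof}

\section{One ergodic Gibbs measure for each slope}

The results of the introduction are consequences of the following statement, which is proved in Sections~\ref{sec:tools}--\ref{sec:single}.

\begin{thm}\label{thm:key}
Let $\mu,\mu'$ be $\cL$-ergodic $p$-optimal measures with slopes $u,u'$. If $(u+u')/2$ is non-frozen, then $\mu=\mu'$.
\end{thm}

Fix a non-frozen $u$ and choose $p$ with $u\in\Phi(p)$. We claim that $\Phi(p)=\{u\}$. By ergodic decomposition, each extreme point of the compact convex set $\Phi(p)$ is the slope of an $\cL$-ergodic $p$-optimal measure. By Theorem~\ref{thm:key}, any two distinct extreme points lie on a common side of the square $[-1,1]^2$. No three sides of a square meet pairwise, so if there were more than one extreme point they would all lie on one side. This is impossible, as $u$ is interior. The claim follows.

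If $\tau$ were affine on a segment in $(-1,1)^2$, a supporting plane at the midpoint would touch the graph of $\tau$ along the whole segment. The claim excludes this, which proves Theorem~\ref{thm:convex}.

By the claim and Theorem~\ref{thm:key}, there is only one $\cL$-ergodic $p$-optimal measure, and hence only one $\cL$-invariant $p$-optimal measure. Call it $\mu_u$. A $\Z^2$-invariant $p$-optimal measure exists, so $\mu_u$ is $\Z^2$-invariant and does not depend on $N$. It is Gibbs by Lemma~\ref{lem:LR}. By Lemma~\ref{lem:flat}(2), every $\cL$-ergodic Gibbs measure of slope $u$ equals $\mu_u$. This proves Theorem~\ref{thm:main}.

The measure in Corollary~\ref{cor:local} is $Q_n(\,\cdot\mid\xi_n)$, and its relative entropy with respect to $Q_n$ is $o(n^2)$ by Lemma~\ref{lem:flat}(1). By subadditivity and concavity of entropy, every limit point of its spatial averages is $p$-optimal, and therefore equals $\mu_u$.

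\section{Tools}\label{sec:tools}

\subsection{Linked pairs and trails}

Given configurations $\sigma,\sigma'$, call an edge \emph{active} if they disagree on it, and orient it according to $\sigma$. Each vertex has $0$, $2$ or $4$ active edges, half of them incoming. A \emph{link} at a vertex is a matching of its incoming active edges with its outgoing active edges. A \emph{linked pair} $\omega=(\sigma,\sigma',\pi)$ consists of two configurations and a link at every vertex.

At a vertex with at most two active edges, put $W_v(\omega)=w_v(\sigma)w_v(\sigma')$. At a vertex with four, name the edges by compass directions, and let $W_v(\omega)$ depend only on the matching:
\[
\{NS,EW\}\mapsto\tfrac12(a^2+b^2-c^2),\quad
\{NW,SE\}\mapsto\tfrac12(a^2+c^2-b^2),\quad
\{NE,SW\}\mapsto\tfrac12(b^2+c^2-a^2).
\]
These numbers are positive by \eqref{eq:acute}. A vertex with $w_v(\sigma)=a$ admits the first and second matchings, one with weight $b$ the first and third, and a saddle the second and third. So in every case the sum of $W_v$ over the links at $v$ is $w_v(\sigma)w_v(\sigma')$.

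The \emph{lift} of a measure on pairs is obtained by choosing the links independently, with probabilities proportional to $W_v$. Gibbs measures for linked pairs are defined with the weights $\prod_{v\in\Lambda} W_v$, by resampling the inner edges of $\Lambda$ and the links in $\Lambda$. The lift of a product of Gibbs measures is such a measure. A \emph{finite modification} of $\omega$ is a linked pair which differs from it at finitely many edges and vertices. Since all weights are positive, a Gibbs measure has the following property:
\begin{equation}\tag{F}\label{eq:F}
\text{if an event is almost sure, then almost surely it contains every finite modification of $\omega$.}
\end{equation}

The links partition the active edges into directed \emph{trails}, each closed or bi-infinite. An infinite trail has two ends, its \emph{past} and its \emph{future}, where half-infinite paths which eventually coincide define the same end. Let $k=k(\omega)\in\{0,1,\dots,\infty\}$ be the number of infinite trails. It is unchanged by finite modifications.

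To \emph{reverse} a trail is to exchange $\sigma$ and $\sigma'$ on its edges, keeping all matchings. The result is a linked pair, and
\begin{equation}\label{eq:rev}
\text{reversing trails preserves $\sigma+\sigma'$ and every weight $W_v$.}
\end{equation}
Indeed, at a vertex with two active edges the local arrangements of $\sigma$ and $\sigma'$ are either kept or exchanged, and at a vertex with four the matching is unchanged. Reversing all trails exchanges $\sigma$ and $\sigma'$. The \emph{skeleton} of $\omega$ is what remains when the orientations of the trails are forgotten.

Reversing a closed trail is a finite modification which preserves weights. So, under a Gibbs measure,
\begin{equation}\label{eq:closed}
\begin{gathered}
\text{given the skeleton and the orientations of the infinite trails,}\\
\text{the closed trails have independent uniform orientations.}
\end{gathered}
\end{equation}

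\subsection{Averages along trails}\label{sec:palm}

Let $\rho$ be an $\cL$-invariant measure on linked pairs. Fix representatives of the finitely many $\cL$-orbits of edges. Let $\rho^\bullet$ be the finite measure on \emph{rooted} linked pairs $(\omega,e)$ obtained from $\rho$ by summing over the active representatives $e$. Let $S$ move the root to the next edge of its trail, and then translate by $\cL$ so that the root is again a representative. By invariance of $\rho$, the bijection $S$ preserves $\rho^\bullet$.

For a bounded function $F$, Birkhoff's theorem shows that the forward and backward averages of $F\circ S^n$ converge almost everywhere to the same limit. This limit depends only on $\omega$ and the trail $\gamma$ of the root, and we denote it by $A_F(\gamma)$. If $F$ is local, then the forward average along an infinite trail depends only on its future and is unaffected by finite modifications. The same holds for the backward average and the past.

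Let $\chi(e)$ be the unit vector along an active edge $e$, and let $\chi(e)=0$ on other edges. The \emph{drift} of a trail is $A_\chi(\gamma)$. Closed trails have zero drift. A trail with non-zero drift has only $O(n)$ edges within distance $n$ of any given one of its edges.

\subsection{Swapping infinite trails preserves the Gibbs property}

\begin{lemma}\label{lem:swap}
Let $\mu,\mu'$ be $\cL$-ergodic $p$-optimal measures with slopes $u,u'$, and let $\rho$ be the lift of $\mu\otimes\mu'$. For $t\in[0,1]$, let $\rho^t$ be obtained from $\rho$ by reversing each infinite trail independently with probability $t$. Then $\rho^t$ is an $\cL$-invariant Gibbs measure for linked pairs. Under it, almost surely, $\sigma$ is $((1-t)u+tu')$-flat and $\sigma'$ is $(tu+(1-t)u')$-flat.
\end{lemma}

\begin{proof}
Let $\mathbf Q_n$ be the lift of $Q_n\otimes Q_n$. By \eqref{eq:opt}, $D(\rho_n\|\mathbf Q_n)=o(n^2)$. In $\Lambda_n$, the operation reverses some of the trail segments which run from one boundary edge to another. By \eqref{eq:rev} this leaves the $\mathbf Q_n$-probability of the pattern unchanged. The old pattern is determined by the new one together with the set of reversed boundary edges, so $H(\rho^t_n)\ge H(\rho_n)-O(n)$. Thus $D(\rho^t_n\|\mathbf Q_n)=o(n^2)$, and the proof of Lemma~\ref{lem:LR} shows that $\rho^t$ is Gibbs.

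For the slopes, work with $\omega\sim\rho$ and the indicators $I_\gamma$ of reversal, and write $\gamma_e$ for the trail through $e$. Let $\langle\cdot\rangle$ denote the limit of $|\Lambda_n|^{-1}$ times the sum over the active edges meeting $\Lambda_n$. Then $\langle\chi\rangle=(u-u')/2$, and the new first configuration has empirical slope $u-2\langle\chi(e) I_{\gamma_e}\rangle$. Applying Birkhoff's theorem for $S$ on each $\cL$-invariant event gives, almost surely,
\begin{equation}\label{eq:drift}
\langle\chi\rangle=\langle A_\chi(\gamma_e)\rangle,\qquad
\langle\chi(e) I_{\gamma_e}\rangle=\langle A_\chi(\gamma_e)I_{\gamma_e}\rangle .
\end{equation}
Given $\omega$, the average of $A_\chi(\gamma_e)(I_{\gamma_e}-t)$ over $\Lambda_n$ has mean zero. Its second moment is at most $Cn^{-4}$ times the number of pairs of edges meeting $\Lambda_n$ which lie on a common trail of non-zero drift. The expectation of this bound tends to zero, by Section~\ref{sec:palm} and bounded convergence. Hence $\langle\chi(e) I_{\gamma_e}\rangle=t(u-u')/2$. So every ergodic component of the first marginal of $\rho^t$ has slope $(1-t)u+tu'$. The second marginal is handled by \eqref{eq:rev}.
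\end{proof}

\subsection{Joining two ends}

\begin{lemma}\label{lem:join}
Let $\rho$ be an $\cL$-invariant Gibbs measure for linked pairs under which $\sigma$ and $\sigma'$ are almost surely flat with non-frozen slopes. Almost surely, for all infinite trails $\gamma,\gamma'$ there is a finite modification of $\omega$ in which one trail has the past of $\gamma$ and the future of $\gamma'$.
\end{lemma}

\begin{proof}
Consider a lattice rectangle with boundary cycle $\mathcal C$, and label the faces inside it by $\{1,\dots,m\}\times\{1,\dots,n\}$. Call it \emph{good} if its four corners are saddles of both $\sigma$ and $\sigma'$, and if both height functions satisfy
\begin{equation}\label{eq:good}
|h(0,j)-h(m+1,j)|\le m-1,\qquad |h(i,0)-h(i,n+1)|\le n-1
\end{equation}
for $1\le i\le m$ and $1\le j\le n$.

We first show that, almost surely, some sequence of good rectangles exhausts the plane. The contrary event is invariant under translations and finite modifications. If it has positive probability, we condition on it, which preserves the hypotheses. By flatness and \eqref{eq:E}, some finite modification makes the origin a saddle of both configurations. By \eqref{eq:F}, the origin is such a double saddle with probability $q>0$.

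Consider an $M\times M$ block of points of $\cL$. By two applications of the Cauchy--Schwarz inequality and one of Jensen's, the expected number of choices of two rows and two columns whose four intersections are double saddles is at least $q^4M^4$. Discard the choices in which the rows or the columns are within $q^4M/10$ steps of each other. For large $M$, some remaining rectangle has double saddles at its corners with probability at least $q^4/2$. Translate it by $\cL$ so that its center is within bounded distance of the origin. With positive probability, the corner event occurs for infinitely many $M$. The side lengths are of order $M$, so \eqref{eq:good} holds for large $M$ by flatness. This is a contradiction.

Now take a good rectangle which meets $\gamma$ and $\gamma'$. Let $Y$ be the set of outside faces sharing an edge with $\mathcal C$. On the inside faces, replace the height function $h$ of $\sigma$ by
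\[
h^+(x)=\min_{y\in Y}\big(h(y)+\|x-y\|_1\big).
\]
We claim that $h^+(x)=h(y_0)+1$ whenever an inside face $x$ is adjacent to $y_0\in Y$. By symmetry take $y_0=(0,j)$ and $x=(1,j)$. We need $h(y_0)-h(y)\le\|x-y\|_1-1$ for all $y\in Y$.
\begin{itemize}
\item For $y=(0,j')$ this is the Lipschitz property.
\item For $y=(i,0)$, the saddle gives $h(0,1)=h(1,0)$, so $h(y_0)-h(y)\le(j-1)+(i-1)$, as required. The top side is the same.
\item For $y=(m+1,j')$, \eqref{eq:good} gives $h(y_0)-h(y)\le m-1+|j-j'|$, as required.
\end{itemize}
So the new function is a height function, and its configuration directs $\mathcal C$ counterclockwise. In the same way, replacing the heights of $\sigma'$ inside by their minimal extension directs $\mathcal C$ clockwise. Thus $\mathcal C$ becomes a directed cycle of active edges, and only edges with both endpoints in the rectangle have changed.

Let $v\in\mathcal C$ be the vertex at which $\gamma$ first reaches the rectangle, and $v'\in\mathcal C$ the vertex at which $\gamma'$ last leaves it. Choose the links in the rectangle so that the path entering at $v$ follows $\mathcal C$ to $v'$ and exits there, immediately if $v=v'$. This prescribes at most one incoming--outgoing pair at each vertex, so it can be completed to a link.
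\end{proof}

\section{Several infinite trails force equality}\label{sec:several}

\begin{prop}\label{prop:iid}
Let $\mu,\mu'$ be as in Theorem~\ref{thm:key}, possibly equal, and let $\rho$ be the lift of $\mu\otimes\mu'$. On the event $\{k\ne1\}$, given the skeleton, all trails have independent uniform orientations.
\end{prop}

\begin{proof}
By \eqref{eq:closed} we need only consider infinite trails, on the event $\{k\ge2\}$. Fix $t\in(0,1)$ and work first under $\rho^t$. Lemmas~\ref{lem:swap} and~\ref{lem:join} apply, since the open segment from $u$ to $u'$ is non-frozen. Reversing the infinite trail through a given edge changes one of the independent reversal indicators. Hence
\begin{equation}\label{eq:quasi}
\text{reversing one infinite trail preserves the null sets of $\rho^t$.}
\end{equation}
Let $F$ be a bounded local function of rooted linked pairs.

\emph{Step 1. All infinite trails have the same average $A_F$.} Join the past of $\gamma$ to the future of $\gamma'$ by Lemma~\ref{lem:join}. By \eqref{eq:F}, the backward and forward averages along the new trail agree. These averages are $A_F(\gamma)$ and $A_F(\gamma')$.

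\emph{Step 2. Reversing $\gamma$ does not change $A_F(\gamma')$ for $\gamma'\ne\gamma$.} Say that a future $(e_n)_{n\ge0}$ \emph{avoids} a set of edges if, for every $r$, the times $n$ at which $e_n$ is within distance $r$ of the set have density zero. Whether a future avoids a half-infinite path depends only on the two ends.

Almost surely, the future of every infinite trail $(e_n)_{n\in\Z}$ avoids its own past. To see this, let $T_n$ be the largest $|j|$ for which $e_{n+j}$ is within distance $r$ of $e_n$. The sequence $(T_n)$ is finite and stationary under $(\rho^t)^\bullet$, so $\{n\colon T_n\ge n\}$ has density zero.

By Lemma~\ref{lem:join} and \eqref{eq:F}, the future of $\gamma'$ therefore avoids the past of $\gamma$. Reversing $\gamma$ and using \eqref{eq:quasi}, it avoids the future of $\gamma$ too. As $F$ is local, the claim follows.

\emph{Step 3. Invariance under reversal.} Let $\lambda$ be the restriction of $(\rho^t)^\bullet$ to the event that $k\ge2$ and the root lies on an infinite trail. Let $R$ reverse the trail of the root. Steps 1 and 2, together with \eqref{eq:quasi}, give $A_F\circ R=A_F$ almost everywhere, because both sides can be computed along another infinite trail. Since $RS=S^{-1}R$, both $\lambda$ and $R_*\lambda$ are $S$-invariant. By Birkhoff's theorem,
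\[
R_*\lambda(F)=R_*\lambda(A_F)=\lambda(A_F\circ R)=\lambda(A_F)=\lambda(F).
\]
Thus $R_*\lambda=\lambda$. So on $\{k\ge2\}$ the measure $\rho^t$ is invariant under reversing the trail through any given edge, and the orientations are independent and uniform given the skeleton.

The law of the skeleton does not depend on $t$. Hence $\rho^t=\rho^{1/2}$ on $\{k\ge2\}$ for all $t\in(0,1)$. For a local event $A$, the probabilities of $A\cap\{k\ge 2\}$ under $\rho^t$ and $\rho$ differ by $O(t)$. Letting $t\to0$ gives $\rho=\rho^{1/2}$ on $\{k\ge2\}$.
\end{proof}

\begin{cor}\label{cor:one}
In the setting of Theorem~\ref{thm:key}, if $\mu\ne\mu'$ then $\rho(k=1)=1$ and $u=u'$.
\end{cor}

\begin{proof}
Suppose that $\rho(k\ne1)>0$. Conditioned on this invariant event, $\sigma$ and $\sigma'$ still have laws $\mu$ and $\mu'$, by ergodicity. By Proposition~\ref{prop:iid} the conditioned measure is invariant under reversing all trails. Hence $\mu=\mu'$.

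If $k=1$ almost surely, then the infinite trail has positive density by the ergodic theorem, so its drift is zero. Now \eqref{eq:drift} gives $u-u'=2\langle\chi\rangle=0$.
\end{proof}

\section{A single infinite trail forces equality}\label{sec:single}

It remains to rule out two distinct measures $\mu,\mu'$ of the same non-frozen slope, whose samples differ by closed trails and one infinite trail. Reversing a long segment of that trail creates two defects in the sample of $\mu$, and a region in which it looks like a sample of $\mu'$. We shall cancel the defects against those of a second pair, and find that $\mu$ itself produces such regions too often.

For a finite set of edges $B$, let $H_B$ be the union of the closed trails meeting $B$ and, for each infinite trail meeting $B$, the shortest segment containing all of its edges in $B$. This set is finite. So, under any probability measure on linked pairs, the probability that $x\in H_B$ tends to zero as the edge $x$ tends to infinity.

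\subsection{Sources and sinks}

Divide each edge into two half-edges, and allow them to be oriented separately. An edge is a \emph{source} if both halves point away from its midpoint, and a \emph{sink} if both point towards it. For distinct edges $x,y$, let $\Omega^{x,y}$ be the set of orientations with two incoming half-edges at each vertex of $\Z^2$, a source at $x$, a sink at $y$ and no other defect, which agree with an ordinary configuration outside a finite set.

Let $\mu$ be a Gibbs measure and $\Lambda$ a box having $x,y$ as inner edges. Define a measure on $\Omega^{x,y}$ by
\[
\mu^{x,y}_\Lambda=\int\mu(d\sigma)\sum_\eta\frac{w_\Lambda(\eta)}{Z_\Lambda(\sigma)}\,\delta_\eta .
\]
Here $\eta\in\Omega^{x,y}$ agrees with $\sigma$ off the inner edges of $\Lambda$, and $Z_\Lambda(\sigma)$ is the total weight of the ordinary patterns on $\Lambda$ with the boundary condition of $\sigma$. For $\Lambda\subset\Lambda'$, the Gibbs property shows that $\mu_\Lambda^{x,y}$ is the restriction of $\mu^{x,y}_{\Lambda'}$ to those $\eta$ whose boundary condition on $\Lambda$ is that of an ordinary pattern. Let $\mu^{x,y}$ be the increasing limit, a $\sigma$-finite measure, and let $|\mu^{x,y}|$ be its total mass.

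By construction, $\mu$ and the measures $\mu^{x,y}$ obey one rule:
\begin{equation}\tag{T}\label{eq:T}
\begin{gathered}
\text{replacing one pattern in a box by another with the same boundary condition,}\\
\text{with or without defects, multiplies measure by the ratio of their weights.}
\end{gathered}
\end{equation}
Lifts of product measures obey the same rule with the weights $W_v$. By countable additivity, a measurable injection which makes finitely many changes and preserves every $W_v$ is measure-preserving.

If $\sigma\in\Omega^{x,y}$ and $\sigma'\in\Omega^{y,x}$, then all four halves of $x$ and $y$ are active. The links produce two paths which start at the midpoint of $x$, and two which end at the midpoint of $y$. We call them \emph{legs}.

\begin{lemma}\label{lem:upper}
Let $\mu$ be an $\cL$-ergodic $p$-optimal measure of non-frozen slope. Then $|\mu^{x,y}|\,|\mu^{y,x}|\le3$. Moreover, for every event $A$ depending on a finite set of edges $B$,
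\[
\mu^{x,y}(A)\,|\mu^{y,x}|\le18\mu(A)+o(1)\qquad\text{as $x$ and $y$ both tend to infinity.}
\]
\end{lemma}

\begin{proof}
Let $\mathbf M$ be the lift of $\mu^{x,y}\otimes\mu^{y,x}$, and $\rho$ the lift of $\mu\otimes\mu$. Number the halves of $x$ and of $y$. Let $E_1$ be the event that the first leg from $x$ ends at $y$, and $E_2$ the event that only the second does. On the remaining event $E_3$, all four legs are infinite.

On $E_1$ and $E_2$, let $\Psi$ reverse the leg just named. On $E_3$, let it reverse the first leg at $x$ and the first leg at $y$. The result is an ordinary linked pair. The map $\Psi$ preserves every $W_v$ and is injective on each $E_i$. We claim that it carries $\mathbf M$ on $E_i$ to $\rho$ on $\Psi(E_i)$.

For $i=1,2$ this is \eqref{eq:T}. Almost every $\omega\in E_3$ differs in finitely many places from a $\rho$-typical linked pair, which has $k\ge2$. By Lemma~\ref{lem:join}, finitely many changes turn $\omega$ into an ordinary linked pair $\omega_1$ in which the two ends to be reversed belong to one trail. Reverse that trail to obtain $\omega_2$. Then $\omega_2$ differs from $\Psi(\omega)$ in finitely many places.

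Partition $E_3$ into countably many pieces according to a box containing all of these finite changes and meeting that trail, the four patterns in this box, and an edge of the trail. On each piece, the step $\omega_1\mapsto\omega_2$ preserves $\rho$ by Proposition~\ref{prop:iid}. The steps $\omega\mapsto\omega_1$ and $\omega_2\mapsto\Psi(\omega)$ multiply measure by ratios of weights, by \eqref{eq:T}. These ratios are reciprocal, since $W_v(\omega_2)=W_v(\omega_1)$ and $W_v(\Psi(\omega))=W_v(\omega)$. This proves the claim.

It follows that $\Psi_*\mathbf M\le3\rho$, which gives the first bound.

For the second, write $\hat\omega=\Psi(\omega)$, and suppose that $x,y\notin H_B(\hat\omega)$. Let $R_x$ reverse the trail through $x$ if there is one and it is infinite, and be the identity otherwise. On $B$, each trail of $\hat\omega$ has been reversed entirely or not at all. So $\omega$ agrees on $B$ with one of
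\[
\hat\omega,\quad R_x\hat\omega,\quad R_y\hat\omega,\quad R_xR_y\hat\omega .
\]
We bound the $\rho$-probability that one of these has its first configuration in $A$. On $\{k\ne1\}$ all four maps preserve $\rho$, by Proposition~\ref{prop:iid}, and the contribution is at most $4\mu(A)$. On $\{k=1\}$ each map is the identity or the reversal of the infinite trail. By \eqref{eq:closed}, the latter has the same effect in law as exchanging $\sigma$ and $\sigma'$. The contribution is thus at most $2\mu(A)$. Altogether,
\[
\mathbf M(\sigma\in A)\le3\big(6\mu(A)+\rho(x\in H_B)+\rho(y\in H_B)\big).\qedhere
\]
\end{proof}

\subsection{The order along the trail is not deterministic}

When $k=1$, let $\gamma$ be the infinite trail. Write $x\prec y$ if both edges lie on $\gamma$ and $x$ comes first. The next lemma uses the fact that the boundary of a large square is connected, and is false in one dimension.

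\begin{lemma}\label{lem:order}
Let $\rho$ be an $\cL$-invariant measure on linked pairs with $\rho(k=1)=1$. Let $o$ be an edge with $\theta=\rho(o\in\gamma)>0$. There are edges $x,y$, both arbitrarily far from $o$, such that
\[
\rho(x\prec o\prec y)\,\rho(y\prec x)\ge\theta^6/200 .
\]
\end{lemma}

\begin{proof}
Identify $z\in\cL$ with the edge $o+z$. Let $g(z)$ be the edge of $\gamma$ nearest to $z$, with ties broken in a translation-equivariant way. Put $O_v=\{g(0)\prec g(v)\}$. For a finite $K\subset\cL$, let $J(K)$ be the shortest segment of $\gamma$ containing $g(K)$. This segment is finite. Hence, for fixed $K$, the segments $J(K)$ and $J(K+v)$ are disjoint with probability tending to one as $v\to\infty$, in which case one precedes the other. In particular, for fixed $z,z'$,
\begin{equation}\label{eq:slow}
\rho\big(O_v\,\triangle\,\{g(z)\prec g(v+z')\}\big)\to0\qquad\text{as }v\to\infty .
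\end{equation}

Let $\vartheta$ be the density of $\gamma$ in $\cL$, an invariant random variable of mean $\theta$. Set $\alpha(v)=\E[\vartheta;O_v]$. As $v\to\infty$ we have $\alpha(v+z)-\alpha(v)\to0$ by \eqref{eq:slow}, and $\alpha(v)+\alpha(-v)\to\theta$ by invariance. Walking from $v$ to $-v$ along the boundary of a large square, we find $v_n\to\infty$ with $\alpha(v_n)\to\theta/2$.

By invariance and \eqref{eq:slow}, $\rho(z\in\gamma,O_v)-\rho(0\in\gamma,O_v)\to0$ for each fixed $z$. Average over $z$ in a large block and use the $L^1$ ergodic theorem. This gives, for each $z$,
\begin{equation}\label{eq:half}
\rho(z\in\gamma,O_{v_n})\to\theta/2,\qquad\rho(z\in\gamma,O_{v_n}^c)\to\theta/2 .
\end{equation}

Now take two independent samples, distinguished by subscripts $1$ and $2$. Let $K\ni0$ be a square block of $\cL$. Let $X$ and $X'$ be the proportions of $K$ and of $K+v_n$ which lie in $\gamma_1\cap\gamma_2$. Let $D_n$ be the event that $J_1(K)$ precedes $J_1(K+v_n)$, while $J_2(K+v_n)$ precedes $J_2(K)$. By \eqref{eq:half}, $\E[X;D_n]\to\theta^2/4$. By the ergodic theorem, $\E|X-X'|\le\eps_K$ uniformly in $n$, where $\eps_K\to0$ as $K$ grows. Jensen's inequality then gives
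\[
\liminf_{n\to\infty}\E[X^2X';D_n]\ge\theta^6/64-\eps_K .
\]

On $D_n$, take distinct $x,z\in K$ and $y\in K+v_n$, all in $\gamma_1\cap\gamma_2$, and name the first two so that $x\prec_1z$. Then $x\prec_1z\prec_1y$ and $y\prec_2x$. Given $M\ge 1$, there are at least $\big(\tfrac12X^2X'-CM^2/|K|\big)|K|^3$ such triples with $|x-z|\ge M$. Take $K$ large and then $n$ large. Some deterministic triple with $|x-z|\ge M$ and $|y-z|\ge M$ satisfies $\rho(x\prec z\prec y)\rho(y\prec x)\ge\theta^6/200$. Translate it by $-z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

Suppose that $\mu\ne\mu'$, and let $\rho$ be the lift of $\mu\otimes\mu'$. By Corollary~\ref{cor:one}, $\rho(k=1)=1$ and the two measures have the same non-frozen slope. So Lemma~\ref{lem:upper} applies to each of them. Choose $o$ and $\theta$ as in Lemma~\ref{lem:order}, and fix $\delta>0$. Distinct ergodic measures are mutually singular, so there is an event $A$, depending on a finite set of edges $B\ni o$, with
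\[
\mu(A)\le\delta,\qquad\mu'(A^c)\le\delta .
\]

On the event $\{x\prec y\}$, reverse the part of $\gamma$ between the midpoints of $x$ and $y$. The first configuration then lies in $\Omega^{y,x}$ and the second in $\Omega^{x,y}$. This map is injective, since exactly one leg of the image runs from $y$ to $x$. By \eqref{eq:T} it carries $\rho$ on $\{x\prec y\}$ to a restriction of the lift of $\mu^{y,x}\otimes\mu'^{\,x,y}$. Exchanging the roles of $x$ and $y$, we get in particular
\begin{equation}\label{eq:low1}
|\mu^{x,y}|\,|\mu'^{\,y,x}|\ge\rho(y\prec x).
\end{equation}

Let $G$ be the event that $x\prec o\prec y$ and that all edges of $\gamma$ in $B$ lie strictly between $x$ and $y$. On $G$, the reversal above acts on $B$ as the reversal of all of $\gamma$. The event $G$ does not depend on the orientations of the closed trails. So by \eqref{eq:closed} we may reverse those too without changing probabilities, and the first configuration then agrees with $\sigma'$ on $B$. Hence
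\begin{equation}\label{eq:low2}
\mu^{y,x}(A)\,|\mu'^{\,x,y}|\ge\rho(G,\ \sigma'\in A)\ge\rho(x\prec o\prec y)-\rho(x\in H_B)-\rho(y\in H_B)-\delta .
\end{equation}

Multiply \eqref{eq:low1} and \eqref{eq:low2}, and let $x,y$ tend to infinity through the pairs given by Lemma~\ref{lem:order}. Regrouping the four factors and applying Lemma~\ref{lem:upper} to $\mu$ and to $\mu'$ gives
\[
\frac{\theta^6}{200}-\delta-o(1)\le\Big(\mu^{y,x}(A)\,|\mu^{x,y}|\Big)\Big(|\mu'^{\,x,y}|\,|\mu'^{\,y,x}|\Big)\le3\big(18\delta+o(1)\big).
\]
Since $\theta$ does not depend on $\delta$, this is false for small $\delta$. Therefore $\mu=\mu'$. \qed

\section{Discussion and open questions}

\begin{enumerate}
\item Theorems~\ref{thm:main} and~\ref{thm:convex} should hold for all triangles. When the triangle is obtuse, one of the three matching weights is negative. One may restore positivity by sometimes tying all four edges at a vertex together, but the sets which can be reversed are then clusters rather than trails, and Section~\ref{sec:single} does not apply. Some restriction is necessary: for $c>a+b$ the model has antiferroelectric order, and the second assertion of Theorem~\ref{thm:main} fails at slope zero.

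\item For each $\Delta\in(0,1)$ our results cover an interval of values of $a/b$, and transfer matrices with the same $\Delta$ commute. Can the Yang--Baxter equation carry the results to the remaining values of $a/b$?

\item In \cite{Sheffield,CPST} swapping also shows that ergodic Gibbs measures are extremal. Is $\mu_u$ extremal? Lemma~\ref{lem:order} relies on translation invariance, so it cannot be applied directly to the extremal components of $\mu_u$.

\item We expect that two independent samples of $\mu_u$ have no infinite trail at all. The proof above does not show this.
\end{enumerate}

\end{document}
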